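\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\nb}[2]{\Vert #1\Vert_{#2\to #2}}
\newcommand{\ncb}[2]{\Vert #1\Vert_{\cb,#2}}
\newcommand{\nN}[2]{\Vert #1\Vert_{L_{#2}(\cN)}}
\DeclareMathOperator{\supp}{supp}
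\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title[The optimal constant in the de Leeuw restriction theorem]{The optimal constant in the noncommutative de Leeuw restriction theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a discrete subgroup of a unimodular Lie group $G$ with finitely many components, and let $1<p<\infty$. For a finitely supported function $m$ on $\Gamma$ we show that
\[
\inf_{M|_\Gamma=m}\Vert T_M:L_p(\widehat G)\to L_p(\widehat G)\Vert_{\cb}
=\Vert S_m:\cS_p(\ell_2\Gamma)\to\cS_p(\ell_2\Gamma)\Vert_{\cb},
\]
where $T_M$ is a Fourier multiplier and $S_m$ a Herz--Schur multiplier. This identifies the best constant in the completely bounded local de Leeuw theorem. It follows that for $p\neq2$ the restriction theorem holds for $\Gamma<G$ if and only if $\Gamma$ is amenable. In particular it fails for $\SL(n,\Z)<\SL(n,\R)$.

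In real rank one we show that the constant on the ball $\Vert\Ad_g\Vert\le\rho$ is $O(\log\rho)$, where the known bounds were powers of $\rho$. For nonamenable discrete subgroups of $\SL(2,\R)$ or $\SL(2,\C)$ and $2<p<\infty$, the completely bounded constant has exact order $(\log\rho)^{\max\{1/p,\,1-2/p\}}$.
\end{abstract}

\maketitle

\section{Introduction}

De Leeuw \cite{DeLeeuw} proved that a continuous symbol of a bounded Fourier multiplier on $L_p(\R^n)$ can be restricted to any subgroup without increasing the multiplier norm. Jodeit \cite{Jodeit} showed that, conversely, every multiplier on $\Z^n$ is such a restriction. Both questions make sense for a discrete subgroup $\Gamma$ of a unimodular group $G$. A symbol $M\in C_b(G)$ acts by $T_M\lambda(f)=\lambda(Mf)$ on the noncommutative $L_p$-space $L_p(\widehat G)$ of the group von Neumann algebra, and the restriction problem asks whether
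\begin{equation}\label{Eqn=Restriction}
\Vert T_{M|_\Gamma}:L_p(\widehat\Gamma)\to L_p(\widehat\Gamma)\Vert\le\Vert T_M:L_p(\widehat G)\to L_p(\widehat G)\Vert .
\end{equation}

Caspers, Parcet, Perrin and Ricard \cite{CPPR} proved \eqref{Eqn=Restriction} when $G$ has small almost $\Gamma$-invariant neighbourhoods. This covers amenable $\Gamma$, but not lattices in noncompact simple Lie groups. Caspers, Janssens, Krishnaswamy-Usha and Miaskiwskyi \cite[Theorem A]{CJKM} removed the hypothesis at the price of a factor $c(\supp M|_\Gamma)^{-1}$ on the right hand side. Here $c(U)\in[0,1]$ measures how nearly invariant a small neighbourhood can be under conjugation by $U$. For reductive $G$ and supports in
\[
B_\rho^G=\{g\in G\mid\Vert\Ad_g\Vert\le\rho\}
\]
they bounded this factor by $\rho^{d/4}$, with $d$ the largest dimension of a nilpotent orbit \cite[Theorem B]{CJKM}. Janssens and Oudejans \cite{JO} estimated $c$ for more general Lie groups. These results leave open whether any loss is necessary.

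\medskip

A related problem compares $T_m$, for a function $m$ on $\Gamma$, with the Herz--Schur multiplier $S_m:[y_{s,t}]\mapsto[m(st^{-1})y_{s,t}]$ on the Schatten class $\cS_p(\ell_2\Gamma)$. Their completely bounded norms agree for amenable groups \cite{NR}, \cite{CS}. Gonz\'alez-P\'erez, Parcet, P\'erez Garc\'ia and Wang \cite{GPPW} recently showed that this fails for free groups, and they expected that restriction should have counterexamples too. For symbols supported in the ball of radius $n$ of a free group, Arhancet \cite{Arhancet} showed that the largest ratio of the two norms is at least of order $n^{|1-2/p|}$. His upper bound is exponential in $n$, and polynomial for radial symbols.

\medskip

We show that in a Lie group the two problems are the same. Write $\nb{T}{p}$ and $\ncb{T}{p}$ for the norm and the completely bounded norm of a map between $L_p$-spaces.

\begin{definition}
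Let $U\subseteq\Gamma$ be finite and nonempty. Let $\kappa_p(U)$ be the least constant such that
\[
\nb{T_{M|_\Gamma}}{p}\le\kappa_p(U)\,\nb{T_M}{p}
\]
for all $M\in C_b(G)$ with $\supp(M|_\Gamma)\subseteq U$. Define $\kappa_p^{\cb}(U)$ in the same way with completely bounded norms on both sides. Following \cite{GPPW}, let $\cR_p(U)$ be the supremum of $\ncb{T_m}{p}/\ncb{S_m}{p}$ over nonzero $m$ supported in $U$.
\end{definition}

In this notation \cite{CJKM} bounds $\kappa_p(U)$ and $\kappa^{\cb}_p(U)$ by $c(U)^{-1}$.

\medskip

\noindent{\bf Theorem A.} {\it Let $G$ be a unimodular Lie group with finitely many components, let $\Gamma<G$ be discrete and let $1<p<\infty$. For every finitely supported $m:\Gamma\to\C$,
\[
\inf\{\ncb{T_M}{p}\mid M\in C_b(G),\ M|_\Gamma=m\}=\ncb{S_m}{p},
\]
and the infimum may be taken over $C_c^\infty(G)$. Hence $\kappa_p^{\cb}(U)=\cR_p(U)$ for every finite nonempty $U\subseteq\Gamma$.}

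\medskip

Thus the optimal constant does not depend on $G$. The inequality $\geq$ is known \cite{CS}, \cite{LS}. The new part is the extension of a Schur multiplier on $\Gamma$ to a Fourier multiplier on $G$; the noncommutative Jodeit theorem of \cite{WXY} starts from a Fourier multiplier on a lattice. The reason behind Theorem A is that a symbol concentrated very near $\Gamma$ only sees the conjugation action of $\Gamma$ infinitesimally close to the identity, and this action is amenable. Together with the examples of \cite{GPPW}, \cite{Arhancet}, this settles the restriction problem for these pairs.

\medskip

\noindent{\bf Theorem B.} {\it Let $\Gamma<G$ be as in Theorem A. If $\Gamma$ is not amenable, there is $M\in C_0(G)$ such that $T_M$ is completely bounded on $L_p(\widehat G)$ for all $1<p<\infty$, while $T_{M|_\Gamma}$ is unbounded on $L_p(\widehat\Gamma)$ for all $p\ne2$. Consequently, for each $p\in(1,\infty)\setminus\{2\}$ the following are equivalent: {\rm(i)} $\Gamma$ is amenable; {\rm(ii)} $c(\Gamma)=1$; {\rm(iii)} inequality \eqref{Eqn=Restriction} holds for all $M\in C_b(G)$.}

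\medskip

So some loss is necessary. In rank one it is exponentially smaller than $\rho^{d/4}$. Put
\[
p^*=\max\{p,p'\},\qquad \alpha(p)=\max\Big\{\frac1{p^*},\,1-\frac2{p^*}\Big\}.
\]
For $G$ of real rank one let $Q$ be the volume entropy of its symmetric space, scaled to have maximal sectional curvature $-1$. Thus $Q=1$ for $\SL(2,\R)$ and $Q=2$ for $\SL(2,\C)$.

\medskip

\noindent{\bf Theorem C.} {\it Let $G$ be a connected simple Lie group of real rank one with finite centre, and let $\Gamma<G$ be discrete and nonamenable. Let $p\in(1,\infty)\setminus\{2\}$ and $U_\rho=\Gamma\cap B_\rho^G$. For $\rho\ge2$,
\[
(\log\rho)^{\alpha(p)}\lesssim\kappa_p^{\cb}(U_\rho)\lesssim\log\rho,
\qquad
(\log\rho)^{1-2/p^*}\lesssim\kappa_p(U_\rho)\lesssim\log\rho .
\]
If $p^*>Q$, both upper bounds improve to $(\log\rho)^{\alpha(p)}$. The upper bounds hold for all discrete subgroups, with constants depending only on $G$ and $p$.}

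\medskip

For $\SL(2,\Z)<\SL(2,\R)$, for instance, the bound $\rho^{1/2}$ of \cite{CJKM} becomes $(\log\rho)^{\alpha(p)}$. This is optimal for every $p\neq 2$ in the completely bounded case, and for $p^*\ge3$ in the bounded case. We also obtain the order of the Fourier--Schur ratio of free balls. For $2<p^*<3$ it exceeds the lower bound of \cite{Arhancet}.

\medskip

\noindent{\bf Corollary D.} {\it Let $B_n$ be the ball of radius $n\geq 1$ in the free group $\F_r$, $2\le r<\infty$, and let $p\in(1,\infty)\setminus\{2\}$. Then $\cR_p(B_n)\approx n^{\alpha(p)}$, with constants depending on $p$ and $r$.}

\medskip

We do not determine the exact power of $\log\rho$ in the whole range $p^*\le Q$, nor for $\kappa_p$ when $p^*<3$. In higher rank, Theorems A and B and the lower bounds of Theorem C hold, but we have no logarithmic upper bound.

\medskip

\noindent{\it Structure of the paper.} Section \ref{Sect=Prelim} fixes notation. Sections \ref{Sect=A} and \ref{Sect=B} prove Theorems A and B. Section \ref{Sect=Lower} gives the lower bounds of Theorem C. The geometric arguments come last: Section \ref{Sect=Upper} derives the upper bounds from a key lemma, which is proved in Section \ref{Sect=Key}.

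\section{Multipliers on noncommutative $L_p$-spaces}\label{Sect=Prelim}

\subsection{Group von Neumann algebras}
Groups are locally compact, second countable and unimodular, with Haar measure $\mu$ and left regular representation $\lambda$. The algebra $\cL(G)=\lambda(G)''$ carries the Plancherel trace $\tau$, and $L_p(\widehat G)=L_p(\cL(G),\tau)$. We identify $L_2(\widehat G)$ with $L_2(G)$. For $a\in\cL(G)$ let $L_a$ and $R_a$ be left and right multiplication by $a$, and put $g\cdot a=\lambda(g)a\lambda(g)^*$. We say that $a$ has \emph{frequency support} in a compact set $C$ if it lies in the weak$^*$ closed span of $\lambda(C)$.

\subsection{Complete boundedness}
For a map $T$ between $L_p$-spaces we put $\ncb{T}{p}=\sup_r\nb{\id_{M_r}\otimes T}{p}$, where $M_r$ has its usual trace $\tr$. If $T$ acts on a Schatten class and $N$ is an injective semifinite von Neumann algebra, then $\ncb{T\otimes\id_{L_p(N)}}{p}\le\ncb{T}{p}$; see \cite[Chapter 3]{Pisier} and \cite{Connes}.

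\subsection{Multipliers}
For bounded $M$ the map $T_M$ is pointwise multiplication on $L_2(G)$, and its norms on $L_p$ are computed on $L_2\cap L_p$. If $\psi$ is continuous and positive definite with $\psi(e)=1$, then $T_\psi$ is unital completely positive on $\cL(G)$ and completely contractive on every $L_p(\widehat G)$.

The adjoint of $T_M$ is $T_{\overline M}$, and $\lambda(f)\mapsto\lambda(\overline f)$ intertwines these two maps. So both norms of $T_M$ are unchanged by $p\mapsto p'$. By interpolation they increase with $p^*$. The same holds for $S_m$. We may therefore assume $p\ge2$ whenever convenient.

If $m$ is extended by zero from a subgroup of $\Gamma$ to $\Gamma$, the norms of $T_m$ do not decrease. The norm $\ncb{S_m}{p}$ is unchanged, since the new symbol is block diagonal over the cosets.

\subsection{Martingales and Lipschitz functions}
Let $(d_l)$ be a finite sequence of martingale differences in a matrix algebra. Pisier and Xu \cite{PX} proved that for $2\le p<\infty$,
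\begin{equation}\label{Eqn=BG}
\Big\Vert\sum d_l\Big\Vert_p^2\approx_p\Big\Vert\sum d_l^*d_l\Big\Vert_{p/2}+\Big\Vert\sum d_ld_l^*\Big\Vert_{p/2}.
\end{equation}
Interpolation gives, for $1\le q\le2\le p<\infty$,
\begin{equation}\label{Eqn=Type}
\Big\Vert\sum d_l\Big\Vert_q\le2\Big(\sum\Vert d_l\Vert_q^q\Big)^{1/q},\qquad
\Big(\sum\Vert d_l\Vert_p^p\Big)^{1/p}\le2\Big\Vert\sum d_l\Big\Vert_p .
\end{equation}
Potapov and Sukochev \cite{PS} proved that for $1<p<\infty$, a Lipschitz function $F$ on $\R$, and self-adjoint operators $a,b$ with $a-b\in\cS_p$,
\begin{equation}\label{Eqn=PS}
\Vert F(a)-F(b)\Vert_{\cS_p}\le C_p\,\mathrm{Lip}(F)\,\Vert a-b\Vert_{\cS_p}.
\end{equation}

\section{Theorem A: Restrictions of Fourier multipliers are Schur multipliers}\label{Sect=A}

\subsection{The restriction inequality}
Part (i) below is known, see \cite[Theorem 4.2]{CS} and \cite[Theorem 1.19]{LS}. Part (ii) is needed only for the bounded case of Theorem C. The test elements are of the kind used in \cite{CPPR} and \cite{CJKM}.

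\begin{proposition}\label{Prop=Restrict}
Let $G$ be a unimodular Lie group, $\Gamma<G$ discrete, $1<p<\infty$, $M\in C_b(G)$ and $m=M|_\Gamma$.
\begin{itemize}
\item[(i)] $\ncb{S_m}{p}\le\ncb{T_M}{p}$.
\item[(ii)] If $Z=\Gamma\cap\ker\Ad$ is finite, then $\nb{S_m}{p}\le|Z|^2\,\nb{T_M}{p}$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $p\geq2$ and let $T_M$ be bounded. Averaging translates of $M$ does not increase its multiplier norms, so we may assume that $M$ is smooth. Let $h_l=\lambda(u_l)^*\lambda(u_l)$, where the $u_l\in C_c(G)$ have supports shrinking to $e$ and $\Vert h_l\Vert_2=1$. We claim that for $s,t\in\Gamma$,
\begin{equation}\label{Eqn=Intertwine}
\big\Vert (T_M-m(st^{-1}))\big(\lambda(s)h_l^{2/p}\lambda(t)^*\big)\big\Vert_p\to0 .
\end{equation}
After translating $M$ we may take $s=t=e$. Let $\psi$ be continuous and positive definite with $\psi(e)=1$. The analytic functions $z\mapsto\tau(T_\psi(h_l^{2z})h_l^{2-2z})$ are bounded by $1$ on $0<\re z<1$, and they tend to $1$ at $z=1/2$. By normal families and the maximum principle they tend to $1$ at $z=1/p$. Uniform convexity gives $\Vert T_\psi h_l^{2/p}-h_l^{2/p}\Vert_p\to0$. By linearity, the claim holds for symbols in the Fourier algebra $A(G)$. Now take $\psi$ smooth with compact support. Then $M\psi\in C_c^\infty(G)\subseteq A(G)$ and $T_Mh_l^{2/p}=T_{M\psi}h_l^{2/p}+o(1)$. This proves \eqref{Eqn=Intertwine}.

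(i) For a finite block matrix $Y=[y_{s,t}]$, the matrix $[y_{s,t}\otimes\lambda(s)h_l^{2/p}\lambda(t)^*]$ is unitarily equivalent to $Y\otimes h_l^{2/p}$, so it has norm $\Vert Y\Vert_p$. Apply $\id\otimes T_M$ and use \eqref{Eqn=Intertwine}.

(ii) The group $\Gamma$ is a disjoint union of $|Z|$ sets on which $\Ad$ is injective. So it suffices to prove $\Vert S_mY\Vert_p\le\nb{T_M}{p}\Vert Y\Vert_p$ for a scalar matrix $Y$ indexed by $I_1\times I_2$, where $\Ad$ is injective on each of the finite sets $I_i$. Let $D$ consist of all $s^{-1}s'$ with $s\ne s'$ in the same $I_i$. We first arrange that
\begin{equation}\label{Eqn=Orth}
\tau(h_l\,(g\cdot h_l))\to0,\qquad g\in D.
\end{equation}
Choose $\xi\in\mathfrak g^*$ fixed by no element of $D$, and $0\ne f\in C_c(\mathfrak g)$. Let $u(\exp\varepsilon H)$ be a multiple of $e^{iR\xi(H)}f(H)$. As $\varepsilon\to0$, the function $(u^**u)(\exp\varepsilon H)$, suitably normalized, converges uniformly and with bounded support to $e^{iR\xi(H)}(f^**f)(H)$, where the last convolution is Euclidean. As $R\to\infty$, the inner product of this function with its image under $\Ad_g$ tends to $0$ by the Riemann--Lebesgue lemma. A diagonal sequence satisfies \eqref{Eqn=Orth}.

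The three lines lemma for $z\mapsto h_l^z\lambda(g)h_l^z$ on $0\le\re z\le1/2$ now gives $\Vert h_l^{1/p}\lambda(g)h_l^{1/p}\Vert_p\to0$ for $g\in D$. Hence the rows $V_i=(\lambda(s)h_l^{1/p})_{s\in I_i}$ satisfy $\Vert V_i^*V_i-1\otimes h_l^{2/p}\Vert_p\to0$. By H\"older's inequality, used first on the left and then on the right,
\[
\Vert V_1YV_2^*\Vert_p^2=\Vert V_2Y^*V_1^*V_1YV_2^*\Vert_{p/2}
=\Vert(Y\otimes h_l^{1/p})V_2^*\Vert_p^2+o(1)=\Vert Y\Vert_p^2+o(1).
\]
The same holds for $S_mY$. Finally $T_M(V_1YV_2^*)=V_1S_m(Y)V_2^*+o(1)$ by \eqref{Eqn=Intertwine}.
\end{proof}

\subsection{Localization at the identity}
In this subsection and the next, $G$ need not be a Lie group. We work in the von Neumann algebra $\cB=B(L_2(G))^{**}$, and all strong limits are taken in its universal representation. For $g\in G$ let $E_g\in\cB$ be the infimum of the projections $T_{1_V}$ over the neighbourhoods $V$ of $g$. Put $E=E_e$ and $R_g=R_{\lambda(g)}$. Then
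\[
E_g=R_gER_g^*=L_{\lambda(g)}EL_{\lambda(g)}^* .
\]
If $\Vert TT_{1_V}\Vert\to0$ as $V$ shrinks to $g$, then $TE_g=0$. In particular $T_\phi E_g=\phi(g)E_g$ for $\phi\in C_b(G)$. It follows that $T_{\phi_k}\to E_g$ strongly whenever the $\phi_k$ are continuous, $|\phi_k|\le1=\phi_k(g)$, and their supports shrink to $g$.

Fix unit vectors $0\le\xi_k\in C_c(G)$ with supports shrinking to $e$, smooth if $G$ is a Lie group, and put
\[
\psi_k(g)=\langle\lambda(g)\xi_k,\xi_k\rangle .
\]
Let $\cC$ be the C$^*$-algebra of those $b\in\cL(G)$ for which $g\mapsto g\cdot b$ is norm continuous. Translations are continuous on $A(G)$, so $T_{\psi_k}(\cC)\subseteq\cC$.

\begin{lemma}\label{Lem=Local}
For $b\in\cC$ we have $L_{T_{\psi_k}(b)}E=T_{\psi_k}L_bE$ and $L_bE=R_bE$.
\end{lemma}

\begin{proof}
Define isometries $J,J_0:L_2(G)\to L_2(G;L_2(G))$ by $(J\eta)(y)=\eta(y)\lambda(y)^*\xi_k$ and $(J_0\eta)(y)=\eta(y)\xi_k$. Then
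\[
J^*(L_b\otimes1)J=L_{T_{\psi_k}(b)},\qquad J^*(L_b\otimes1)J_0=T_{\psi_k}L_b,
\]
as one checks for $b=\lambda(g)$ and extends to $\cL(G)$ by normality. Since $\Vert(J-J_0)T_{1_V}\Vert\to0$ as $V$ shrinks to $e$, the first identity follows.

For the second we may assume, by norm density, that $b=\int f(g)\,(g\cdot b_0)\,dg$ with $f\in C_c(G)$ and $b_0\in\cC$. Let $\eta\in C_c(G)$ be supported in an open neighbourhood $V$ of $e$. Put $\eta_g(y)=\eta(y)(f(y^{-1}g)-f(g))$. Then $\lambda(\eta)b-b\lambda(\eta)=\int(g\cdot b_0)\lambda(\eta_g)\,dg$, so
\[
\Vert(R_b-L_b)T_{1_V}\Vert\le\Vert b_0\Vert\int_G\sup_{y\in V}|f(y^{-1}g)-f(g)|\,dg .
\]
This tends to $0$ as $V$ shrinks.
\end{proof}

Let $\cA_0$ be the set of bounded sequences $a=(a_j)$ in $\cC$ whose frequency supports shrink to $e$, and for which $L_{a_j}E$ and $L_{a_j^*}E$ converge strongly. Let $\cA$ be its closure in $\ell_\infty(\cC)$. For $a\in\cA$ put $\sigma(a)=\lim_jL_{a_j}E$.

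\begin{lemma}\label{Lem=Symbol}
The space $\cA$ is a unital $G$-invariant C$^*$-algebra, and $\sigma:\cA\to E\cB E$ is a unital $*$-homomorphism with commutative range. It is equivariant when $G$ acts on $E\cB E$ by conjugation with $L_{\lambda(g)}R_g^*$. Moreover:
\begin{itemize}
\item[(i)] $EL_{a_j}\to\sigma(a)$ strongly for all $a\in\cA$;
\item[(ii)] for $b\in\cC$, the sequence $\widetilde b=(T_{\psi_j}(b))_j$ lies in $\cA_0$ and $\sigma(\widetilde b)=EL_bE$.
\end{itemize}
\end{lemma}

\begin{proof}
By approximation it suffices to consider $a,b\in\cA_0$. Choose open neighbourhoods $V_j$ shrinking to $e$ that contain the frequency supports of $a_j$ and $a_j^*$. The projections $P_j=T_{1_{V_j}}$ tend strongly to $E$, and they satisfy $L_{a_j}E=P_jL_{a_j}E$ and $EL_{a_j}=EL_{a_j}P_j$. The first relation gives $\sigma(a)\in E\cB E$. The second gives
\[
EL_{a_j}=EL_{a_j}E+EL_{a_j}(P_j-E)\to\sigma(a).
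\]
This proves (i), and hence $\sigma(a^*)=\sigma(a)^*$. Next,
\[
L_{a_j}L_{b_j}E=L_{a_j}(L_{b_j}E-\sigma(b))+L_{a_j}E\sigma(b)\to\sigma(a)\sigma(b).
\]
So $\cA_0$ is a $*$-algebra and $\sigma$ is multiplicative. As $R_{a_j}E=L_{a_j}E$, the same computation gives $R_{a_j}L_{b_j}E\to\sigma(a)\sigma(b)$. But $R_{a_j}L_{b_j}E=L_{b_j}R_{a_j}E=L_{b_ja_j}E$, which tends to $\sigma(b)\sigma(a)$. So the range is commutative. Equivariance holds because $L_{\lambda(g)}R_g^*$ commutes with $E$. Part (ii) follows from Lemma \ref{Lem=Local} and $T_{\psi_j}\to E$.
\end{proof}

\subsection{The extension theorem}
Let $\Gamma$ act topologically amenably on a compact space $\Xi$. This means \cite[Section 4.3]{BO} that for finite $F\subseteq\Gamma$ and $\varepsilon>0$ there are functions $0\le f_s\in C(\Xi)$, zero for $s$ outside a finite set $I\subseteq\Gamma$, such that
\begin{equation}\label{Eqn=Amenable}
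\sum_sf_s=1,\qquad\sum_t|\gamma\cdot f_t-f_{\gamma t}|\le\varepsilon\quad(\gamma\in F).
\end{equation}
By a small perturbation we may take $f_s>0$ for $s\in I$.

The factorization in the next proof follows the transference for amenable groups and actions in \cite{NR}, \cite{GP}. Injectivity is used as in the study of inner amenability \cite{LP}. The final convexity step is the one that produces quasicentral approximate units \cite{Arveson}.

\begin{theorem}\label{Thm=Extension}
Let $\Gamma<G$ be discrete. Assume that $\cL(G)$ is injective, and that $G$ acts continuously on a nonempty compact space $\Xi$ on which $\Gamma$ acts amenably. Let $1<p<\infty$, let $m:\Gamma\to\C$ be finitely supported and let $\delta>0$. Then there is a convex combination $\psi$ of the $\psi_k$ such that
\[
M(g)=\sum_{\gamma\in\Gamma}m(\gamma)\psi(g\gamma^{-1})
\]
satisfies $M|_\Gamma=m$ and $\ncb{T_M}{p}\le\ncb{S_m}{p}+\delta$.
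\end{theorem}

\begin{proof}
\emph{Step 1: a partition of unity in $\cA$.}
An orbit map $G\to\Xi$ represents $C(\Xi)$ by multiplication operators on $L_2(G)$. Compose this with a conditional expectation of $B(L_2(G))$ onto $\cL(G)$. As the expectation is an $\cL(G)$-bimodule map, we get a unital positive $G$-equivariant map $\Phi:C(\Xi)\to\cL(G)$. By equivariance its range lies in $\cC$. By Lemma \ref{Lem=Symbol},
\[
\pi(f)=\sigma\big(\widetilde{\Phi(f)}\big)=EL_{\Phi(f)}E
\]
defines a unital positive equivariant map into the commutative algebra $\sigma(\cA)$.

Fix $\varepsilon>0$ and take $(f_s)$ as in \eqref{Eqn=Amenable} for $F=\supp m$. Put $a_s=(a_{s,j})_j=\widetilde{\Phi(f_s)}$ for $s\in I$. These elements of $\cA$ are positive and invertible, with sum $1$. For $\gamma\in F$ let $\theta_\gamma=\sum_t\pi(f_{\gamma t})^{1/2}\pi(\gamma\cdot f_t)^{1/2}$. By commutativity,
\[
0\le E-\theta_\gamma=\frac12\sum_t\big(\pi(f_{\gamma t})^{1/2}-\pi(\gamma\cdot f_t)^{1/2}\big)^2\le\frac12\sum_t\pi(|f_{\gamma t}-\gamma\cdot f_t|)\le\varepsilon .
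\]
So there is $c_\gamma=(c_{\gamma,j})_j\in\cA$ with $\Vert c_\gamma\Vert\le\varepsilon$ and $\sigma(c_\gamma)=E-\theta_\gamma$.

\emph{Step 2: asymptotic contractions.}
For $k\ge j$ and $0\le\re z\le1/2$ define
\[
W^z_{j,k}(x)=\big[T_{\psi_k}\big(\lambda(s)^*a_{s,j}^z\,x\,a_{t,j}^z\lambda(t)\big)\big]_{s,t\in I}.
\]
We claim that for $1<q<\infty$,
\begin{equation}\label{Eqn=W}
\limsup_j\,\sup_{k\ge j}\,\ncb{W^{1/(2q)}_{j,k}}{q}\le1 .
\end{equation}
Let $C_z$ be the column $(\lambda(s)^*a_{s,j}^z)_{s\in I}$, so that $W^z_{j,k}(x)=(\id\otimes T_{\psi_k})(C_zxC_{\bar z}^*)$. If $\re z=1/2$, then $C_z^*C_z=1$, and $W_{j,k}^z$ is completely contractive on $L_1$.

If $\re z=0$, a Stinespring dilation of $T_{\psi_k}$ bounds the completely bounded norm on $L_\infty$ by $\Vert N_z\Vert^{1/2}\Vert N_{\bar z}\Vert^{1/2}$, where $N_z=(\id\otimes T_{\psi_k})(C_zC_z^*)$. We have $\Vert N_z\Vert\le|I|$, and the diagonal entries of $N_z$ equal $1$. The other entries have the form $T_{\psi_k}(\lambda(s)^*u_j\lambda(t))$ with $s\ne t$ and $u\in\cA$. For $u\in\cA_0$ this vanishes when $k\ge j$ and $j$ is large, since the frequency support of $\lambda(s)^*u_j\lambda(t)$ shrinks to $s^{-1}t\ne e$. By density, $\sup_{k\ge j}\Vert N_z-1\Vert\to0$ for each such $z$.

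Stein's interpolation theorem bounds the logarithm of the norm at $z=1/(2q)$ by the Poisson integral of the logarithms of these boundary bounds. Dominated convergence gives \eqref{Eqn=W}.

\emph{Step 3: factorization through $S_m$.}
With adjoints taken on $L_2$, set
\[
K_{j,k}=\big(W_{j,k}^{1/(2p')}\big)^*(S_m\otimes\id)W_{j,k}^{1/(2p)}+\sum_{\gamma\in F}m(\gamma)L_{c_{\gamma,j}}T_{\psi_k(\,\cdot\,\gamma^{-1})}.
\]
By \eqref{Eqn=W} and injectivity of $\cL(G)$, there is $j_0$ such that
\begin{equation}\label{Eqn=K}
\ncb{K_{j,k}}{p}\le(1+\varepsilon)\ncb{S_m}{p}+\varepsilon\Vert m\Vert_1,\qquad k\ge j\ge j_0 .
\end{equation}
Enlarge $j_0$ so that $\supp\psi_k\cap\Gamma=\{e\}$ for $k\ge j_0$. Omitting the index $j$, the first term of $K_{j,k}$ is
\begin{equation}\label{Eqn=Expand}
\sum_{s,t\in I}m(st^{-1})\,L_{a_s^{1/(2p')}}R_{a_t^{1/(2p')}}\,T_{\psi_k^2(s^{-1}\,\cdot\,t)}\,L_{a_s^{1/(2p)}}R_{a_t^{1/(2p)}} .
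\end{equation}
In particular the $K_{j,k}$ are completely bounded on $L_1$ and $L_\infty$, uniformly in $j$ and $k$.

Fix $s,t\in I$ and put $\gamma=st^{-1}$. As $k\to\infty$, the middle factor in \eqref{Eqn=Expand} tends strongly to $E_\gamma=R_\gamma ER_\gamma^*$. We have $R_aR_\gamma=R_\gamma R_{\gamma\cdot a}$. So by Lemma \ref{Lem=Local} the summand tends to $m(\gamma)R_\gamma L_{u_j}EL_{v_j^*}R_\gamma^*$, where
\[
u=a_s^{1/(2p')}(\gamma\cdot a_t)^{1/(2p')},\qquad v=a_s^{1/(2p)}(\gamma\cdot a_t)^{1/(2p)} .
\]
By Lemma \ref{Lem=Symbol}, $L_{u_j}EL_{v_j^*}$ tends strongly to $\sigma(uv^*)=\pi(f_s)^{1/2}\pi(\gamma\cdot f_t)^{1/2}$. Summing over $s,t$ and adding the second term of $K_{j,k}$, we get
\begin{equation}\label{Eqn=Limit}
\lim_j\lim_kK_{j,k}=\sum_{\gamma\in F}m(\gamma)R_\gamma(\theta_\gamma+\sigma(c_\gamma))R_\gamma^*=\sum_{\gamma\in F}m(\gamma)E_\gamma .
\end{equation}

\emph{Step 4: convexity and interpolation.}
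Let $M_k=\sum_\gamma m(\gamma)\psi_k(\,\cdot\,\gamma^{-1})$. Then $T_{M_k}$ also tends to the right hand side of \eqref{Eqn=Limit}. Since the limits are taken in the bidual, $0$ lies in the closure of $\{T_{M_k}-K_{j,k}\mid k\ge j\ge j_0\}$ for the weak topology of the Banach space $B(L_2(G))$. By the Hahn--Banach theorem, there are convex combinations $T_M-K$ of these operators with arbitrarily small norm on $L_2$.

These combinations are uniformly completely bounded on $L_1$ and $L_\infty$. As $1<p<\infty$, interpolation lets us arrange $\ncb{T_M-K}{p}\le\varepsilon$. The map $K$ still satisfies \eqref{Eqn=K}, and $M$ has the required form. It remains to take $\varepsilon$ small.
\end{proof}

\subsection{Proof of Theorem A}
The inequality $\ge$ is Proposition \ref{Prop=Restrict}(i). For the converse we check the hypotheses of Theorem \ref{Thm=Extension}. Let $G^0$ be the identity component. The algebra $\cL(G^0)$ is injective by \cite[Corollary 6.9]{Connes}, and injectivity passes to the finite extension $G$. Let $KAN$ be an Iwasawa decomposition of the adjoint group of $G^0/\mathrm{Rad}(G^0)$, and let $P<G^0$ be the preimage of $AN$. Then $P$ is closed, solvable and cocompact in $G$. Every discrete subgroup therefore acts amenably on $\Xi=G/P$ by \cite[Theorem 5.4.1]{BO}. \qed

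\section{Theorem B: Failure of the restriction theorem}\label{Sect=B}

\subsection{A filtration on the free group}\label{Sect=Filtration}
We use the filtration from \cite{GPPW}. Let $Y$ be a finitely supported block matrix indexed by $\F_2$, and write $|s|$ for the word length. For $l\ge0$ let $\cE_l$ keep the entries $(s,t)$ for which $s=t$, or the reduced words $s,t$ have a common suffix of length $l$. The $\cE_l$ are block diagonal conditional expectations decreasing to the diagonal expectation $\cE_\infty$. The difference $d_l=\cE_lY-\cE_{l+1}Y$ consists of the off-diagonal entries for which the longest common suffix has length $l$.

The next proposition is due to \cite{GPPW} and \cite{Arhancet}, up to the choice of cutoff. We include the short proof.

\begin{proposition}\label{Prop=Radial}
Let $m_n(g)=i^{|g|}(1-|g|/n)_+$ on $\F_2$, $n\geq2$. For $2\le p<\infty$,
\[
\ncb{S_{m_n}}{p}\lesssim_p1,\qquad\nb{T_{m_n}}{p}\gtrsim_pn^{1-2/p}.
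\]
\end{proposition}

\begin{proof}
On the support of $d_l$ we have $|st^{-1}|=|s|+|t|-2l$. So for $|z|=1$ the symbol $z^{|st^{-1}|}$ acts off the diagonal as the martingale transform $\sum z^{-2l}d_l$, followed by multiplication by diagonal unitaries. By \eqref{Eqn=BG} these maps are uniformly completely bounded. The symbol $m_n$ is their average against a rotated Fej\'er kernel.

Let $\omega_k=3^{-k/2}\sum_{|g|=k}\lambda(g)$. The element $\omega_1$ is distributed as $2\cos\theta$ for the Kesten measure $\frac{6\sin^2\theta}{\pi(4-3\cos^2\theta)}d\theta$ on $[0,\pi]$. The three-term recursion gives $\omega_k=\frac23\cot\theta\sin k\theta+\frac43\cos k\theta$ for $k\ge1$; see \cite{FTP}. Let $x=\sum_{k=1}^n(-i)^k\omega_k$. Summing geometric series gives $|x(\theta)|\lesssim\min\{n,\mathrm{dist}(\theta,\frac\pi2\Z)^{-1}\}$, so $\Vert x\Vert_p\lesssim n^{1-1/p}$. On the other hand $T_{m_n}x=\sum_{k=1}^n(1-k/n)\omega_k\gtrsim n^2$ on $[0,1/n]$. This interval has measure $\approx n^{-3}$, so $\Vert T_{m_n}x\Vert_p\gtrsim n^{2-3/p}$.
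\end{proof}

\subsection{Proof of Theorem B}\label{Sect=ProofB}
Let $\Gamma$ be nonamenable. The kernel of $\Ad$ on $G^0$ is central, so the linear group $\Ad(\Gamma\cap G^0)$ is nonamenable. By the Tits alternative \cite{Tits} it contains $\F_2$, and hence so does $\Gamma$.

Let $\mathcal X$ be the Fr\'echet space of all $M\in C_0(G)$ for which the increasing norms $\ncb{T_M}{q}$, $q=2,3,\dots$, are finite. Fix $p>2$. The map $M\mapsto\nb{T_{M|_\Gamma}}{p}\in[0,\infty]$ is a lower semicontinuous extended seminorm on $\mathcal X$. If it were finite on a nonmeagre set, the uniform boundedness principle would give $C$ and $q$ such that $\nb{T_{M|_\Gamma}}{p}\le C\ncb{T_M}{q}$ on $\mathcal X$. Theorem A would then yield $\nb{T_{m_n}}{p}\le C\ncb{S_{m_n}}{q}$ for all $n$, contradicting Proposition \ref{Prop=Radial}.

By Baire's theorem some $M\in\mathcal X$ has unbounded restriction for all the exponents $2+1/l$, $l\geq1$. By monotonicity in $p^*$, it has unbounded restriction for all $p\ne2$. This also proves (iii)$\Rightarrow$(i). The implications (i)$\Rightarrow$(ii)$\Rightarrow$(iii) are \cite[Theorem 8.7]{CPPR} and \cite[Theorem A]{CJKM}. \qed

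\begin{remark}
Let $p^{-1}=\sum_jp_j^{-1}$. By \cite[Lemma 4.2]{CJKM}, the symbol $M(s_1\cdots s_n)$ is a $(p_1,\dots,p_n)$-multiplier if and only if $M$ is a $p$-multiplier. So for the groups of Theorem A and $p\in(1,\infty)\setminus\{2\}$, the hypothesis $c(\Gamma)=1$ of the multilinear restriction theorem \cite[Theorem C]{CJKM} is also necessary.
\end{remark}

\section{Theorem C: Lower bounds from free subgroups}\label{Sect=Lower}

Proposition \ref{Prop=Radial} gives the exponent $1-2/p$. For the exponent $1/p$ we add up many symbols, each of which is large when words are cut at one particular place. The Fourier norm collects all the contributions, whereas the Schur norm essentially sees one.

Call a word in $\F_2$ \emph{positive} if it contains no inverse generators. Let $m$ be supported on positive words of length $n\geq1$. For $0\le k\le n$ let $K_k$ be the largest completely bounded $\cS_p$-norm of a Schur multiplier with symbol $(a,b)\mapsto m(acb)$. Here $c$ is a fixed positive word of length $k$, and $a,b$ run over the positive words of fixed lengths $r$ and $n-k-r$. Note that $K_k\ge\Vert m\Vert_\infty$.

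\begin{lemma}\label{Lem=Schur}
For $2<p\le4$ we have $\ncb{S_m}{p}^2\lesssim_p\sum_{k=0}^nK_k^2$.
\end{lemma}

\begin{proof}
With the notation of Section \ref{Sect=Filtration} put $y_l=S_md_l$, so that $S_mY=\sum_ly_l$. Let $P$ be the projection onto a block of $\cE_{l+k}$. We claim that $\Vert y_lP\Vert_p\le K_k\Vert d_lP\Vert_p$.

If the block is a single point, this follows from $\Vert m\Vert_\infty\le K_k$. Otherwise it consists of the words with a given suffix $c^{-1}v$, where $|c|=k$ and $|v|=l$. The entries of $d_lP$ then lie at $s=av$, $t=b^{-1}c^{-1}v$, with $st^{-1}=acb$ reduced. On these entries the symbol of $S_m$ agrees with the direct sum, over $r=|a|$, of symbols occurring in the definition of $K_k$, extended by zero. This proves the claim. Summing $p$-th powers over the blocks gives
\begin{equation}\label{Eqn=Cond}
\Vert\cE_{l+k}(y_l^*y_l)\Vert_{p/2}\le K_k^2\Vert\cE_{l+k}(d_l^*d_l)\Vert_{p/2}\le K_k^2\Vert d_l\Vert_p^2 .
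\end{equation}
Now write
\[
\sum_ly_l^*y_l=\sum_l\cE_{l+n}(y_l^*y_l)+\sum_{k=0}^{n-1}\sum_l(\cE_{l+k}-\cE_{l+k+1})(y_l^*y_l).
\]
The nonzero columns of $y_l$ are indexed by words of length at most $l+n$, so $\cE_{l+n}(y_l^*y_l)$ is diagonal. Hence the first sum is dominated by $\Vert m\Vert_\infty^2\cE_\infty(Y^*Y)$. For fixed $k$, the inner sum in the second term is a sum of martingale differences. As $1<p/2\le2$, inequalities \eqref{Eqn=Type} and \eqref{Eqn=Cond} bound its $\cS_{p/2}$-norm by
\[
4K_k^2\Big(\sum_l\Vert d_l\Vert_p^p\Big)^{2/p}\le16K_k^2\Vert Y\Vert_p^2 .
\]
The sum $\sum_l y_ly_l^*$ is treated in the same way, with $s=acv$ and $t=b^{-1}v$. We conclude by \eqref{Eqn=BG}.
\end{proof}

\begin{proposition}\label{Prop=Walsh}
Let $2<p\le4$ and $L\ge1$. There is a nonzero symbol $m$ on $\F_2$, supported on words of length $3L$, with $\ncb{T_m}{p}\gtrsim_pL^{1/p}\,\ncb{S_m}{p}$.
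\end{proposition}

\begin{proof}
Identify positive words with strings of bits and put $\vartheta=1/2-1/p$. On positive words of length $3L$ define
\[
m=\sum_{\nu=0}^Lm^{(\nu)},\qquad m^{(\nu)}(i_1\cdots i_{3L})=\prod_{j=\nu+1}^{\nu+L}(-1)^{i_ji_{j+L}} .
\]

\emph{The Schur norm.} In $m^{(\nu)}(acb)$ with $|a|=r$ and $|c|=k$, the $j$-th factor depends on both $a$ and $b$ only if $r+k-L<j\le r$. There are at most $(L-\max\{k,|r-L-\nu|\})_+$ such factors. Each has multiplier norm at most $\sqrt2$ on $\cS_\infty$ and $1$ on $\cS_2$, hence completely bounded norm at most $2^\vartheta$ on $\cS_p$. The other factors act isometrically. Summing over $\nu$ gives $K_k\lesssim_pL+(k+1)2^{\vartheta(L-k)}$. By Lemma \ref{Lem=Schur},
\[
\ncb{S_m}{p}\lesssim_pL^{3/2}+2^{\vartheta L}\lesssim_p2^{\vartheta L}.
\]

\emph{The Fourier norm.} Index $M_{2^L}$ by $\{0,1\}^L$. Consider the unitaries $D=\sum_ue_{u,u}\otimes\lambda(u)$ and $H=2^{-L/2}[(-1)^{u\cdot v}]\otimes1$, and let
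\[
x=DHDHD=2^{-L}\sum_{u,v,w}(-1)^{u\cdot v+v\cdot w}\,e_{u,w}\otimes\lambda(uvw).
\]
Then $\Vert x\Vert_p=2^{L/p}$. If $uvw=i_1\cdots i_{3L}$, the sign is $\prod_{j=1}^{2L}(-1)^{i_ji_{j+L}}$. Multiplication by $m^{(\nu)}$ removes exactly the factors that link the first $L+\nu$ letters to the remaining ones. So $(\id\otimes T_{m^{(\nu)}})x$ is a column times a row over $\cL(\F_2)$, and its support projection has trace at most $1$. The support of $y=(\id\otimes T_m)x$ therefore has trace at most $L+1$.

For $\nu\le\nu'$ we have $m^{(\nu)}m^{(\nu')}=\prod_{j=\nu+1}^{\nu'}(-1)^{v_j(u_j+w_j)}$, whose mean is $2^{\nu-\nu'}\geq0$. So the mean of $m^2$ is at least $L+1$, and $\Vert y\Vert_2^2\ge2^L(L+1)$. By H\"older's inequality,
\[
\Vert y\Vert_p\ge(L+1)^{-\vartheta}\Vert y\Vert_2\ge2^{L/2}(L+1)^{1/p}.
\]
Hence $\ncb{T_m}{p}\ge2^{\vartheta L}L^{1/p}$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem C]
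Let $\Gamma<G$ be any pair as in Theorem A with $\Gamma$ nonamenable, and let $p>2$. As in Section \ref{Sect=ProofB}, $\Gamma$ contains $\F_2$. Its words of length at most $n$ lie in $B^G_\rho$ once $\rho\geq C^n$, for a fixed $C>1$. By Theorem A, every nonzero finitely supported $m$ with support in $U$ satisfies
\[
\kappa_p(U)\ge\nb{T_m}{p}/\ncb{S_m}{p},\qquad\kappa^{\cb}_p(U)\ge\ncb{T_m}{p}/\ncb{S_m}{p}.
\]
For bounded $\rho$ take $m=\delta_e$. For large $\rho$, Proposition \ref{Prop=Radial} gives the exponent $1-2/p$ for both constants. Proposition \ref{Prop=Walsh} gives the exponent $1/p$ for $\kappa_p^{\cb}$ when $p\le3$.
\end{proof}

\section{Theorem C: Upper bounds in real rank one}\label{Sect=Upper}

Let $G$ be as in Theorem C and let $\Gamma$ be any discrete subgroup. Let $X=G/K$ be the symmetric space, with base point $o$ and maximal sectional curvature $-1$. From now on $|g|=d(o,go)$. By the $KAK$ decomposition, $|g|$ is a constant multiple of $\log\Vert\Ad_g\Vert$. We have $\mu\{|g|\le r\}\lesssim e^{Qr}$. No implied constant below depends on $\Gamma$ or on the size of the matrix coefficients.

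\begin{theorem}\label{Thm=Upper}
Let $2<p<\infty$, $n\geq 1$, and let $m:\Gamma\to\C$ be supported in $\{|g|\le n\}$. For every $r\ge1$,
\[
\nb{\id_{M_r}\otimes T_m}{p}\le C_{G,p}\,n\,\nb{\id_{M_r}\otimes S_m}{p}.
\]
If $p>Q$, the factor $n$ may be replaced by $n^{\alpha(p)}$.
\end{theorem}

We compare the norm of an element with the Schatten norms of certain corners of its matrix. For $p=\infty$ such comparisons go back to Haagerup \cite{Haagerup} and Buchholz \cite{Buchholz}; see \cite{TY} for hyperbolic groups.

\subsection{Separated corners}
Let $\overline X=X\cup\partial X$ be the visual compactification. Call two closed sets $A,B\subseteq\overline X$ \emph{separated} if $A\cap B\cap\partial X=\emptyset$. By negative curvature and compactness, there is then $R$ such that
\begin{equation}\label{Eqn=Separated}
d(o,[a,b])\le R,\qquad a\in A\cap X,\ b\in B\cap X .
\end{equation}

Let $\Omega$ be a Borel fundamental domain for $G/\Gamma$. Let $\cN=L_\infty(\Omega)\overline\otimes M_r\overline\otimes B(\ell_2\Gamma)$, with its natural trace $\Tr$. We regard $x=\sum_gx_g\otimes\lambda(g)\in M_r\otimes\cL(\Gamma)$ as the constant function $[x_{st^{-1}}]_{s,t}$ in $\cN$. The notation $\Vert x\Vert_p$ continues to refer to the finite trace $\tr\otimes\tau$, which we abbreviate to $\tau$. We regard a bounded Borel function $\phi$ on $X$ as the diagonal element $h\mapsto\mathrm{diag}(\phi(hs^{-1}o))_{s\in\Gamma}$ of $\cN$. Let $\chi_\varrho$ be the indicator of the closed ball of radius $\varrho$ about $o$.

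The Schatten norm of $(\phi_1x\phi_2)(h)$ makes sense for all $h\in G$, and it is a function on $G/\Gamma$. Invariance of the measure on $G/\Gamma$ therefore gives, with $\phi^g(a)=\phi(ga)$,
\begin{equation}\label{Eqn=Invariance}
\nN{\phi_1^g\,x\,\phi_2^g}{p}=\nN{\phi_1x\phi_2}{p},\qquad g\in G .
\end{equation}

\begin{lemma}\label{Lem=Corner}
Let $A,B$ be separated, $\varrho\ge1$ and $2\le q\le\infty$. Then
\[
\nN{\chi_\varrho1_A\,x\,1_B}{q}\lesssim_{A,B}\varrho^{1/q}\Vert x\Vert_q .
\]
\end{lemma}

\begin{proof}
The case $q=\infty$ is clear. For $q=2$, unfolding the integral gives
\[
\nN{\chi_\varrho1_Ax1_B}{2}^2=\sum_{g\in\Gamma}\Vert x_g\Vert_2^2\;\mu\{h\in G\mid|h|\le\varrho,\ ho\in A,\ hgo\in B\}.
\]
For such $h$, the point $h^{-1}o$ is within $\varrho$ of $o$, and within $R$ of $[o,go]$ by \eqref{Eqn=Separated}. So the measure is $O(\varrho)$. Now interpolate.
\end{proof}

\subsection{Proof of the upper bounds}
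The converse to Lemma \ref{Lem=Corner} is the main point. We prove it in Section \ref{Sect=Key}.

\begin{lemma}[Key Lemma]\label{Lem=Key}
There is a finite family $\mathcal P$ of separated pairs, depending only on $G$, with the following property. Let $2<p<\infty$ and $n\ge1$. Let $w\in M_r\otimes\C[\Gamma]$ have frequency support in $\{|g|\le n\}$, and put $N=\max_{(A,B)\in\mathcal P}\nN{1_Aw1_B}{p}$. Then $\Vert w\Vert_p\lesssim n^{1-1/p}N$. If $p>Q$, then
\[
\Vert w\Vert_p\lesssim n^{(1-3/p)_+}N .
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{Thm=Upper}, assuming Lemma \ref{Lem=Key}]
Let $w=(\id\otimes T_m)x$ and $(A,B)\in\mathcal P$. If $a\in A$, $b\in B$ and $d(a,b)\le n$, then $d(o,a)\le n+R$ by \eqref{Eqn=Separated}. Hence, in every fibre over $\Omega$,
\[
1_Aw1_B=(\id\otimes S_m)(\chi_{n+R}1_A\,x\,1_B).
\]
Lemma \ref{Lem=Corner} gives $N\lesssim n^{1/p}\nb{\id_{M_r}\otimes S_m}{p}\Vert x\Vert_p$. Apply Lemma \ref{Lem=Key} and note that $1/p+(1-3/p)_+=\alpha(p)$.
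\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem C, and of Corollary D]
Apply Theorem \ref{Thm=Upper} with $n\approx\log\rho$. For $\kappa_p^{\cb}$ take the supremum over $r$ and use Proposition \ref{Prop=Restrict}(i). For $\kappa_p$ take $r=1$ and use Proposition \ref{Prop=Restrict}(ii), where $Z$ lies in the finite centre of $G$.

For Corollary D, embed the free group discretely in $\SL(2,\R)$, where $Q=1$. Displacement is at most a constant times word length, so Theorem \ref{Thm=Upper} gives the upper bound. Propositions \ref{Prop=Radial} and \ref{Prop=Walsh} give the lower bound.
\end{proof}

\section{Proof of the key lemma}\label{Sect=Key}

\subsection{A trace formula}
Every triangle in $X$ has a centre, defined up to bounded error. We need a version of this fact in which the variables are separated.

\begin{lemma}\label{Lem=Centre}
There are functions $\phi_{i,l}\in C(\overline X)$, $i=1,2,3$, $l\geq1$, with $\sum_l\prod_i\Vert\phi_{i,l}\Vert_\infty<\infty$ and
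\[
\sum_l\int_G\phi_{1,l}(ha_1)\phi_{2,l}(ha_2)\phi_{3,l}(ha_3)\,dh=1,\qquad a_1,a_2,a_3\in X .
\]
Moreover $\supp\phi_{i,l}\subseteq A_{i,l}$, where $A_{1,l},A_{2,l},A_{3,l}$ are pairwise separated and only finitely many such triples occur.
\end{lemma}

\begin{proof}
Let $\Theta\subseteq\overline X{}^3$ be the closure of the set of triangles in $X$ all of whose sides pass within $R_0$ of $o$. Triangles in $X$ are uniformly slim, so for large $R_0$ every $G$-orbit in $X^3$ meets $\Theta$. No boundary point occurs twice in a triple from $\Theta$. So each point of $\Theta$ has a neighbourhood $A_1\times A_2\times A_3$ with pairwise separated factors. By compactness there is a function $b_0$, strictly positive on $\Theta$, which is a finite sum of nonnegative continuous elementary tensors supported in such sets.

The function $\beta(a)=\int_Gb_0(ha)\,dh$ on $X^3$ is $G$-invariant. It is bounded below by a positive constant, because $\Theta$ is compact and meets every orbit. If $b_0(a)$ and $b_0(ha)$ are both nonzero, then $o$ and $h^{-1}o$ are within a fixed distance of all three sides of $a$. By hyperbolicity $|h|\le R_1$ for a fixed $R_1$. So on $X^3\cap\{b_0>0\}$ the function $\beta$ agrees with
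\[
\beta_0=\int_{|h|\le R_1}b_0(h\,\cdot\,)\,dh .
\]

The function $\beta_0$ belongs to the projective tensor product $\mathcal V=C(\overline X)\widehat\otimes C(\overline X)\widehat\otimes C(\overline X)$, and it is bounded below on $\supp b_0$. Choose a finite sum $b_1$ of nonnegative elementary tensors that vanishes on $\supp b_0$ and is positive on $\{\beta_0=0\}$. The Gelfand spectrum of the Banach algebra $\mathcal V$ is $\overline X{}^3$, so $\beta_0+b_1$ is invertible in $\mathcal V$. The element $b_0(\beta_0+b_1)^{-1}$ equals $b_0/\beta$ on $X^3$, and so it has integral $1$ along every orbit. Expanding it into elementary tensors proves the lemma.
\end{proof}

Fix $R$ such that \eqref{Eqn=Separated} holds with strict inequality for all pairs $(A_{i,l},A_{j,l})$, $i\ne j$. Let $\mathcal P$ consist of these pairs, together with $(\supp\chi_R,\overline X)$ and its flip. From now on $w$ and $N$ are as in Lemma \ref{Lem=Key}, and $\chi=\chi_{n+R}$. Passing to $\left(\begin{smallmatrix}0&w\\w^*&0\end{smallmatrix}\right)$, we may assume $w=w^*$.

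For $y,z\in M_r\otimes\C[\Gamma]$, unfolding gives
\[
\Tr(\phi_{1,l}w\phi_{2,l}y\phi_{3,l}z)=\sum_{g_1g_2g_3=e}\tr(w_{g_1}y_{g_2}z_{g_3})\int_G\phi_{1,l}(ho)\phi_{2,l}(hg_1o)\phi_{3,l}(hg_1g_2o)\,dh .
\]
Here $\phi_{1,l}w\phi_{2,l}=\chi\phi_{1,l}w\phi_{2,l}\chi$, and $\chi$ has finite trace. Summing over $l$, we obtain
\[
\tau(wyz)=\sum_l\Tr\big((\phi_{1,l}w\phi_{2,l})(\chi1_{A_{2,l}}y\phi_{3,l})(1_{A_{3,l}}z1_{A_{1,l}}\chi)\big).
\]
By Lemma \ref{Lem=Corner}, both sides are continuous in $y$ and $z$ for the $L_2$-norm. So the formula holds for all $y,z\in M_r\otimes\cL(\Gamma)$. Put $N_q(y)=\max_{(A,B)\in\mathcal P}\nN{\chi1_Ay1_B}{q}$. H\"older's inequality gives, for self-adjoint $y$ and $z$,
\begin{equation}\label{Eqn=Trilinear}
|\tau(wyz)|\lesssim N\,N_{q_1}(y)\,N_{q_2}(z),\qquad\frac1p+\frac1{q_1}+\frac1{q_2}=1 .
\end{equation}

\subsection{Commutators}
Identify $\overline X$ with the closed unit ball of $T_oX$ by $\exp_o(t\theta)\mapsto\tanh(t/2)\theta$, where $\Vert\theta\Vert=1$. The curvature is at most $-1$, so by Rauch comparison the differential of this map has norm $O(e^{-t})$ at distance $t$ from $o$. The condition $p>Q$ enters only in the next lemma. It is the usual summability threshold for commutators with Lipschitz functions on the boundary; compare \cite{EN}.

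\begin{lemma}\label{Lem=Commutator}
If $p>Q$ and $u$ is Lipschitz on the closed unit ball, then $\nN{[u,w]}{p}\lesssim_uN$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{Lem=Centre} to triples $(a,b,o)$. This gives, entry by entry,
\[
[u,w]=\sum_l\int_GZ_{l,g}\,dg,\qquad Z_{l,g}=\phi_{3,l}(go)\,[u,\phi_{1,l}^g\,w\,\phi_{2,l}^g].
\]
Let $P_g$ be the indicator of the shadow $\{a\in X\mid d(g^{-1}o,[o,a])\le R\}$. By \eqref{Eqn=Separated}, $Z_{l,g}=P_gZ_{l,g}P_g$. On this shadow $|u-u(g^{-1}o)|\lesssim e^{-|g|}$. So \eqref{Eqn=Invariance} yields
\[
\nN{Z_{l,g}}{p}\lesssim e^{-|g|}N\prod_i\Vert\phi_{i,l}\Vert_\infty .
\]
Let $G_j=\{j\le|g|<j+1\}$. For fixed $a$, the points $g^{-1}o$ with $g\in G_j$ and $P_g(a)=1$ form a set of bounded diameter. So $\int_{G_j}P_g\,dg\lesssim1$ uniformly in $j$. By the Cauchy--Schwarz inequality, the map $(Z_g)_g\mapsto\int_{G_j}P_gZ_gP_g\,dg$ is then uniformly bounded from $L_q(G_j;L_q(\cN))$ to $L_q(\cN)$ for $q=\infty$. It is contractive for $q=1$, hence uniformly bounded for $q=p$. Therefore
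\[
\nN{[u,w]}{p}\lesssim N\sum_{j\ge0}e^{-j}\mu(G_j)^{1/p}\lesssim N\sum_{j\ge0}e^{-j(1-Q/p)}\lesssim N.\qedhere
\]
\end{proof}

\begin{lemma}\label{Lem=Lipschitz}
If $p>Q$ and $F:\R\to\C$ is Lipschitz with $F(0)=0$, then $N_p(F(w))\lesssim\mathrm{Lip}(F)\,N$.
\end{lemma}

\begin{proof}
Since $|F(t)|\le\mathrm{Lip}(F)|t|$, we have $\nN{\chi_RF(w)}{p}\le\mathrm{Lip}(F)N$, and likewise with $\chi_R$ on the right. This handles the last two pairs in $\mathcal P$.

For any other pair $(A,B)$, remove the open ball of radius $R$ from $A$. The resulting closed set $A'$ is disjoint from $B$, and it remains to estimate $1_{A'}F(w)1_B$. Fix a smooth function $u$ of modulus one with $u=-1$ on $A'$ and $u=1$ on $B$. Then
\[
2\cdot1_{A'}F(w)1_B=1_{A'}\big(F(w)-F(uwu^*)\big)1_B .
\]
Apply \eqref{Eqn=PS} in each fibre over $\Omega$, and then Lemma \ref{Lem=Commutator}.
\end{proof}

\subsection{Proof of Lemma \ref{Lem=Key}}
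Let $F_\zeta(t)$ denote either $|t|^\zeta$ or $\mathrm{sgn}(t)|t|^\zeta$, with $F_\zeta(0)=0$. Put $\zeta_0=(p-1)/2$ and $q=p/\zeta_0=2p'$. Let $\Lambda$ be the larger of the two numbers $N_q(F_{\zeta_0}(w))$. Taking $y=|w|^{\zeta_0}$ and $z=\mathrm{sgn}(w)|w|^{\zeta_0}$ in \eqref{Eqn=Trilinear} gives
\begin{equation}\label{Eqn=Last}
\Vert w\Vert_p^p\lesssim N\Lambda^2 .
\end{equation}
By Lemma \ref{Lem=Corner}, $\Lambda^2\lesssim n^{1/p'}\Vert w\Vert_p^{p-1}$. This proves the first assertion.

Now let $p>Q$. For $(A,B)\in\mathcal P$ consider the analytic family $\Psi(\zeta)=\chi1_AF_\zeta(w)1_B$. By Lemmas \ref{Lem=Lipschitz} and \ref{Lem=Corner},
\[
\begin{aligned}
\nN{\Psi(\zeta)}{\infty}&\le1&&\text{if }\re\zeta=0,\\
\nN{\Psi(\zeta)}{p}&\lesssim|\zeta|\,N&&\text{if }\re\zeta=1,\\
\nN{\Psi(\zeta)}{2}&\lesssim n^{1/2}\Vert w\Vert_p^{p/2}&&\text{if }\re\zeta=p/2 .
\end{aligned}
\]
On each line the exponent is $p/\re\zeta$, so the three lines lemma applies to $\Psi(\zeta)/(1+\zeta)$.

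If $p\le3$, then $\zeta_0\le1$, and the first two bounds give $\Lambda\lesssim N^{\zeta_0}$. By \eqref{Eqn=Last}, $\Vert w\Vert_p\lesssim N$.

If $p>3$, then $\zeta_0=(1-\theta)+\theta p/2$ with $\theta=(p-3)/(p-2)$. The last two bounds give $\Lambda^2\lesssim N^{2-2\theta}n^\theta\Vert w\Vert_p^{p\theta}$. By \eqref{Eqn=Last},
\[
\Vert w\Vert_p^{p/(p-2)}\lesssim n^{(p-3)/(p-2)}N^{p/(p-2)},
\]
that is, $\Vert w\Vert_p\lesssim n^{1-3/p}N$. This completes the proof of the key lemma, and of Theorem C. \qed

\begin{remark}
For $p=4$ one can take $y=w$ and $z=w^2$ in \eqref{Eqn=Trilinear}. This gives $\Vert w\Vert_4^4\lesssim N^2n^{1/2}\Vert w\Vert_4^2$ without Lemma \ref{Lem=Commutator}. So for $p^*=4$ both constants in Theorem C have exact order $(\log\rho)^{1/2}$, whatever the value of $Q$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Arhancet} C. Arhancet, \emph{Radial Schur multipliers on trees and quantitative Fourier--Schur separation}, arXiv:2610.30832.

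\bibitem{Arveson} W. Arveson, \emph{Notes on extensions of C$^*$-algebras}, Duke Math. J. 44 (1977).

\bibitem{BO} N. Brown, N. Ozawa, \emph{C$^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, AMS, 2008.

\bibitem{Buchholz} A. Buchholz, \emph{Norm of convolution by operator-valued functions on free groups}, Proc. Amer. Math. Soc. 127 (1999).

\bibitem{CJKM} M. Caspers, B. Janssens, A. Krishnaswamy-Usha, L. Miaskiwskyi, \emph{Local and multilinear noncommutative de Leeuw theorems}, Math. Ann. 388 (2024), 4251--4305.

\bibitem{CPPR} M. Caspers, J. Parcet, M. Perrin, \'E. Ricard, \emph{Noncommutative de Leeuw theorems}, Forum Math. Sigma 3 (2015).

\bibitem{CS} M. Caspers, M. de la Salle, \emph{Schur and Fourier multipliers of an amenable group acting on non-commutative $L^p$-spaces}, Trans. Amer. Math. Soc. 367 (2015).

\bibitem{Connes} A. Connes, \emph{Classification of injective factors}, Ann. of Math. 104 (1976).

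\bibitem{EN} H. Emerson, B. Nica, \emph{K-homological finiteness and hyperbolic groups}, J. Reine Angew. Math. 745 (2018).

\bibitem{FTP} A. Fig\`a-Talamanca, M. Picardello, \emph{Harmonic analysis on free groups}, Marcel Dekker, 1983.

\bibitem{GP} A. Gonz\'alez-P\'erez, \emph{Crossed-products extensions of $L_p$-bounds for amenable actions}, J. Funct. Anal. 274 (2018).

\bibitem{GPPW} A. Gonz\'alez-P\'erez, J. Parcet, J. P\'erez Garc\'ia, S. Wang, \emph{Radial Schur multipliers on trees and the failure of Fourier-Schur transference}, arXiv:2610.15881.

\bibitem{Haagerup} U. Haagerup, \emph{An example of a non nuclear C$^*$-algebra, which has the metric approximation property}, Invent. Math. 50 (1979).

\bibitem{JO} B. Janssens, B. Oudejans, \emph{Local noncommutative De Leeuw theorems beyond reductive Lie groups}, J. Lie Theory 35 (2025), 845--860.

\bibitem{Jodeit} M. Jodeit, \emph{Restrictions and extensions of Fourier multipliers}, Studia Math. 34 (1970).

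\bibitem{LS} V. Lafforgue, M. de la Salle, \emph{Noncommutative $L^p$-spaces without the completely bounded approximation property}, Duke Math. J. 160 (2011).

\bibitem{LP} A. T.-M. Lau, A. Paterson, \emph{Inner amenable locally compact groups}, Trans. Amer. Math. Soc. 325 (1991).

\bibitem{DeLeeuw} K. de Leeuw, \emph{On $L_p$ multipliers}, Ann. of Math. 81 (1965).

\bibitem{NR} S. Neuwirth, \'E. Ricard, \emph{Transfer of Fourier multipliers into Schur multipliers and sumsets in a discrete group}, Canad. J. Math. 63 (2011).

\bibitem{Pisier} G. Pisier, \emph{Non-commutative vector valued $L_p$-spaces and completely $p$-summing maps}, Ast\'erisque 247 (1998).

\bibitem{PX} G. Pisier, Q. Xu, \emph{Non-commutative martingale inequalities}, Comm. Math. Phys. 189 (1997).

\bibitem{PS} D. Potapov, F. Sukochev, \emph{Operator-Lipschitz functions in Schatten--von Neumann classes}, Acta Math. 207 (2011).

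\bibitem{Tits} J. Tits, \emph{Free subgroups in linear groups}, J. Algebra 20 (1972).

\bibitem{TY} R. Toyota, Z. Yang, \emph{An operator-valued Haagerup inequality for hyperbolic groups}, arXiv:2311.13651.

\bibitem{WXY} S. Wang, R. Xia, G. Yao, \emph{Proper cocycles, measure equivalence and $L_p$-Fourier multipliers}, arXiv:2506.18320.

\end{thebibliography}

\end{document}
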